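\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\rm\bfseries{Remark}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dmax}{\overline{d}}
\newcommand{\dmin}{\underline{d}}
\newcommand{\G}{\widehat{G}}

\begin{document}

\title[Relations between powers of Dehn twists]{On the relations between powers of Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first prove that, for every $D\geq 12$, the group generated by the $D$-th powers of Dehn twists along an arbitrary collection of curves on an orientable surface of finite type is defined by conjugacy relations alone. For the collection of all curves this was conjectured by Funar, following a question of Ivanov. That question had been answered only for the multiples of an integer depending on the surface. We also show that the presentation fails for $D\leq 5$ in every genus $g\geq 2$. We then prove that the $D$-th powers are the standard generators of a right angled Artin group as soon as $D\geq 11$ and $D$ exceeds all intersection numbers in the collection. The latter condition is optimal.
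\end{abstract}

\maketitle

\section{Introduction and statements}

This paper determines the relations between powers of Dehn twists once the exponents pass a small absolute bound. Let $S$ be a connected oriented surface of finite type, possibly with boundary and punctures, and let $M(S)$ be its mapping class group. A \emph{curve} is an isotopy class of simple closed curves bounding neither a disk nor a once-punctured disk. We write $T_a$ for the Dehn twist along $a$ and $i(a,b)$ for the geometric intersection number. Two curves \emph{cross} if $i(a,b)>0$. Otherwise they are \emph{disjoint}, so that a curve is disjoint from itself.

Following \cite{F}, we let $M(S)(A;D)$ be the group generated by the $T_a^D$ with $a$ in a collection $A$ of curves. When $S$ is closed of genus $g$ and $A$ contains all curves, this is a normal subgroup $M_g[D]$ of $M_g=M(S)$.

\begin{defn}
Let $C$ be a set of curves, $D:C\to\Z_{>0}$ a function, and $G(C,D)$ the subgroup of $M(S)$ generated by the $T_a^{D(a)}$, $a\in C$. The pair $(C,D)$ is \emph{saturated} if both $C$ and $D$ are invariant under $G(C,D)$. In that case we put
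\[
\G(C,D)=\big\langle\, Z_a,\ a\in C \ \big|\ Z_aZ_bZ_a^{-1}=Z_{T_a^{D(a)}(b)},\ a,b\in C\,\big\rangle .
\]
The \emph{natural map} $\G(C,D)\to G(C,D)$ sends $Z_a$ to $T_a^{D(a)}$.
\end{defn}

Every group $M(S)(A;D)$ arises from a saturated pair. Indeed, if $\overline A$ is the union of the $M(S)(A;D)$-orbits of the curves of $A$, then $\overline A$ with the constant function $D$ is saturated, and $G(\overline A,D)=M(S)(A;D)$.

Ivanov (\cite{I2}, Question 12) asked whether high powers of Dehn twists satisfy any relations besides the evident ones. Funar made this precise as follows.

\begin{conj}[\cite{F}, Conjecture 1.4]\label{conj}
Let $C$ be the set of all curves on the closed surface of genus $g$. Then $\G(C,D)\to M_g[D]$ is an isomorphism if $g\geq4$ and $D\geq 3$, or if $g\in\{2,3\}$ and $D\geq 4$.
\end{conj}

The main theorem of \cite{F} was offered as evidence for this conjecture. It builds on work of Crisp and Paris \cite{CP}, and states that $M(S)(A;D)$ is a right angled Artin group for $D\geq 2$ when $S$ has boundary and $A$ is a finite collection subject to a condition called sparseness. Some hypothesis is needed for such a conclusion, since $M_g[D]$ is not a right angled Artin group \cite{CLM}.

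Dahmani \cite{Da} later answered Ivanov's question for the exponents which are multiples of a certain integer depending on the surface. His presentation is phrased in terms of commutators, and his proof uses projection complexes \cite{BBF} and rotating families. The divisibility condition is inherited by the results built on it, such as those of \cite{DHS}. Coulon, Sisto and Wilton (\cite{CSW}, Section 1.2) raise the problem of treating all sufficiently large exponents.

Our first result needs no hypothesis on the curves and no divisibility, and its bound is the same for all surfaces.

\begin{thm}\label{main}
Let $(C,D)$ be a saturated pair on $S$ with $D(a)\geq 12$ for all $a\in C$.
\begin{enumerate}
\item The natural map $\G(C,D)\to G(C,D)$ is an isomorphism.
\item The stabilizer in $G(C,D)$ of any curve $x$ on $S$ is generated by the $T_a^{D(a)}$ with $a\in C$ disjoint from $x$.
\end{enumerate}
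In particular, for every collection $A$ of curves and every integer $D\geq 12$,
\[
M(S)(A;D)=\big\langle\, Z_a,\ a\in \overline A \ \big|\ Z_aZ_bZ_a^{-1}=Z_{T_a^{D}(b)},\ a,b\in \overline A\,\big\rangle .
\]
\end{thm}

Funar also conjectured that $H_1(M_g[D])$ is not finitely generated (\cite{F}, Conjecture 1.2). We obtain this in the same range.

\begin{cor}\label{homology}
Let $g\geq2$ and $D\geq 12$. Then Conjecture \ref{conj} holds, and $H_1(M_g[D];\Z)$ is free abelian of infinite rank, with a basis indexed by the $M_g[D]$-orbits of curves.
\end{cor}

It is shown in \cite{F} that the presentation fails for $D=1$, and for $D=2$ when $g\geq 3$. It also fails for the first exponents allowed by Conjecture \ref{conj}.

\begin{prop}\label{small}
Let $g\geq 2$ and $D\leq 5$, and let $C$ be the set of all curves. Then $\G(C,D)\to M_g[D]$ is not injective.
\end{prop}

\begin{proof}
Take curves $a,b$ with $i(a,b)=1$, and let $d$ be the boundary of the one-holed torus which they fill. Then $T_a,T_b$ satisfy the braid relation and $(T_aT_b)^6=T_d$. For $D\leq5$ the quotient of the braid group $B_3$ by the normal closure of $\sigma_1^D$ is finite \cite{Cox}, say of order $k$. Hence $T_d^{kD}$ is a product of elements $T_c^{\pm D}$ with $c$ non-separating. The corresponding relation does not hold in $\G(C,D)$, because there is a homomorphism $\G(C,D)\to\Z$ sending $Z_c$ to $1$ for separating $c$ and to $0$ for non-separating $c$.
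\end{proof}

\begin{rem}
Thus Conjecture \ref{conj} is decided in every genus, except for the six exponents $6\leq D\leq 11$. We expect it to hold for these, but we have not been able to prove it.
\end{rem}

\begin{rem}
The Birman--Hilden embedding (see \cite{FM}, Section 9.4) sends the standard generators of the braid group $B_n$, $n\geq3$, to Dehn twists. So for every $D\geq 12$, even or odd, the normal closure of $\sigma_1^D$ in $B_n$ is presented by the conjugates of $\sigma_1^D$ and the conjugacy relations between them.
\end{rem}

Our second result says when the given powers generate a right angled Artin group. For a collection $A$ put
\[
H(A)=\langle\, w_a,\ a\in A\mid w_aw_b=w_bw_a \text{ if } i(a,b)=0\,\rangle .
\]
For finite $A$, Koberda \cite{Ko} proved that $w_a\mapsto T_a^D$ embeds $H(A)$ in $M(S)$ for all large $D$. Suppose that all intersection numbers in $A$ are at most $N$. Seo \cite{Seo} showed that $D\geq N^2+N+3$ suffices if $N\geq2$, and $D\geq 7$ if $N=1$. Runnels (\cite{Ru}, Corollary 4.3) gave the bound $D\geq N+15$. We lower these bounds for all $N$ and find the exact one for $N\geq 10$.

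\begin{thm}\label{raag}
Let $A$ be a collection of curves on $S$ with $i(a,b)\leq N$ for all $a,b\in A$. Suppose that
\[
D\geq N+5\qquad\text{or}\qquad D\geq\max(N+1,11).
\]
Then for any integers $k_a$ with $|k_a|\geq D$, the homomorphism $H(A)\to M(S)$ sending $w_a$ to $T_a^{k_a}$ is injective.
\end{thm}

\begin{rem}
One cannot replace $N+1$ by $N$. If $i(a,b)=1$ and $c=T_a^N(b)$, then the largest intersection number in $A=\{a,b,c\}$ is $N$ and $H(A)$ is free, while $T_c^N=T_a^NT_b^NT_a^{-N}$. Note also that Theorem \ref{raag} says nothing about the exponents $2,3,4$, which \cite{CP} and \cite{F} treat for special collections.
\end{rem}

Section 2 sets up a combinatorial variant of the annular projections of Masur and Minsky \cite{MM}. It is defined through dual trees, which Seo \cite{Seo} also uses. Its advantage is that Behrstock's inequality \cite{Be} becomes an inclusion of sets, so that errors do not accumulate along a sequence of curves. Section 3 contains the proofs of the theorems. The main step is Proposition \ref{green}, a Greendlinger lemma of the kind proved by Dahmani, Hagen and Sisto \cite{DHS} for sufficiently divisible exponents. We prove it by induction on the number of twists in a factorization, and we do not rely on \cite{Da} or \cite{DHS}.

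\section{Twisting numbers of curves}

Gluing a one-holed torus to each boundary component of $S$ keeps distinct curves distinct and preserves intersection numbers. Both theorems for the larger surface imply those for $S$. Puncturing the closed torus once changes neither its curves nor its mapping class group, and a sphere with at most three punctures has no curves. We therefore assume from now on that $S$ is a complete hyperbolic surface of finite area without boundary. Curves are represented by geodesics, and their \emph{lifts} are complete geodesics in the universal cover $\HH$.

\subsection{Strands}

The lifts of a curve $a$ are the edges of the \emph{dual tree} of $a$, whose vertices are the complementary regions in $\HH$. If $u$ crosses $a$, then the lifts of $a$ met by any one lift of $u$ form a bi-infinite line in this tree.

\begin{defn}
An \emph{$a$-strand} is a $\pi_1(S)$-orbit of segments of three edges in the dual tree of $a$. If $u$ crosses $a$, then $\pi_a(u)$ is the set of $a$-strands which occur in the lines determined by the lifts of $u$.
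\end{defn}

Fix a lift $\tilde a$ and a generator $\gamma$ of its stabilizer, and label the two sides of $\tilde a$ by $-$ and $+$. Identify $\tilde a$ with $\R$ so that $\gamma$ is the translation by $1$. Orthogonal projection then identifies with $\R$ each of the two open arcs at infinity bounded by the ends of $\tilde a$.

The edges adjacent to $\tilde a$ on a given side cut off pairwise disjoint intervals of $\R$, and we record each such edge by the midpoint of its interval. An $a$-strand $\alpha$ is represented by a segment with middle edge $\tilde a$. It therefore has coordinates $(\alpha^-,\alpha^+)\in\R^2$, well defined up to adding the same integer to both. For two $a$-strands set
\[
n(\alpha,\beta)=\text{the number of integers strictly between }\beta^--\alpha^-\text{ and }\beta^+-\alpha^+ .
\]
This number is symmetric. It depends only on the cyclic order at infinity and on the action of $\pi_1(S)$. Hence a mapping class $f$ induces a bijection from $a$-strands to $f(a)$-strands which preserves $n$ and carries $\pi_a(u)$ to $\pi_{f(a)}(f(u))$.

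Call $\alpha$ and $\beta$ \emph{compatible} if $n(\alpha,\beta)=0$. Let $\dmax_a(u,v)$ and $\dmin_a(u,v)$ be the maximum and the minimum of $n(\alpha,\beta)$ over $\alpha\in\pi_a(u)$ and $\beta\in\pi_a(v)$. Any statement involving $\pi_a(u)$, $\dmax_a(u,v)$ or $\dmin_a(u,v)$ includes the assertion that the curves in parentheses cross $a$.

\begin{lem}\label{basic}
Let $u$ and $v$ cross $a$.
\begin{enumerate}
\item Any three $a$-strands satisfy $n(\alpha,\delta)\leq n(\alpha,\beta)+n(\beta,\delta)+1$. In particular, replacing a strand by a compatible one changes $n$ by at most $1$.
\item Let lifts $\tilde u,\tilde v$ cross $\tilde a$, with coordinates $(\alpha^-,\alpha^+)$ and $(\beta^-,\beta^+)$ there. An integer $k$ lies strictly between $\beta^--\alpha^-$ and $\beta^+-\alpha^+$ if and only if $\gamma^k\tilde u$ crosses $\tilde v$ and $\tilde a$ is the only lift of $a$ crossing both.
\item If $u$ and $v$ are disjoint then $\dmax_a(u,v)=0$. In particular the strands in $\pi_a(u)$ are pairwise compatible, and $\dmax_a(u,v)\leq\dmin_a(u,v)+2$ for all $u,v$.
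\item We have $i(u,v)\geq(\dmax_a(u,v)-1)\,i(u,a)+1$. In particular $\dmax_a(u,v)\leq i(u,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $p=\beta^--\alpha^-$ and $q=\beta^+-\alpha^+$. We have $n(\alpha,\beta)\leq l$ exactly when $p$ and $q$ lie in a closed interval of length $l+1$ with integer ends. Adding two such intervals gives (1).

If $k\in\{p,q\}$, then $\gamma^k\tilde u$ and $\tilde v$ cross a second common lift of $a$. Otherwise their lines in the dual tree share only the edge $\tilde a$, and their ends are linked exactly when $k$ lies between $p$ and $q$. This proves (2), and (3) follows.

For (4), fix a lift $\tilde v$ crossing $\tilde a$ whose strand belongs to a pair realizing $d=\dmax_a(u,v)$. The lifts of $u$ crossing $\tilde a$ fall into $i(u,a)$ orbits under $\gamma$. By (1)--(3), each orbit contains at least $d-1$ lifts which cross $\tilde v$ and share with it no lift of $a$ other than $\tilde a$. One orbit contains $d$ of them. A deck transformation relating two of these crossings preserves $\tilde v$, hence also $\tilde a$, and so is trivial. The crossings therefore project to distinct points of $u\cap v$.
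\end{proof}

\subsection{The action of multitwists}

A \emph{multicurve} is a set $B$ of pairwise disjoint curves, and a \emph{multitwist} on $B$ is a product of powers of the twists along them. Twisting along a curve disjoint from $a$ can move $a$-strands. The next lemma provides a quantity which such twists preserve exactly.

\begin{lem}\label{height}
Let $B$ be a multicurve and $a\in B$. There is an integer valued function $h$ on the set of $a$-strands with the following properties.
\begin{enumerate}
\item The numbers $|h(\beta)-h(\alpha)|$ and $n(\alpha,\beta)$ differ by at most $1$.
\item If $m$ is a multitwist on $B$ with exponent $k$ along $a$, then $h(m\alpha)=h(\alpha)+k$.
\item Let $c\in B$ and $\pi_c(v)\subset\pi_c(y)$. If $v$ crosses $a$, then so does $y$, and $h(\pi_a(v))\subset h(\pi_a(y))$.
\end{enumerate}
\end{lem}

We call $h$ a \emph{height function} for $(B,a)$.

\begin{proof}
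Let $P^-$ and $P^+$ be the two components of the complement of the lifts of $B$ which are adjacent to $\tilde a$. Choose an end $\xi^\pm\in\R$ of a boundary line of $P^\pm$ other than $\tilde a$. All points of $\xi^\pm+\Z$ are ideal points of $P^\pm$. Hence each lift of a curve of $B$ on the side $\pm$ of $\tilde a$ cuts off an interval contained in a unique $[\xi^\pm+j,\xi^\pm+j+1]$, $j\in\Z$. Call $j$ the \emph{index} of this lift. Nested lifts have the same index. Put
\[
h(\alpha)=\lfloor\alpha^+-\xi^+\rfloor-\lfloor\alpha^--\xi^-\rfloor .
\]
If $\alpha$ is the strand of a lift $\tilde v$ at $\tilde a$, then $h(\alpha)$ is the index of any lift of $B$ met by $\tilde v$ on the side $+$, minus the index of any such lift on the side $-$.

The integer $\lfloor\beta^\pm-\xi^\pm\rfloor-\lfloor\alpha^\pm-\xi^\pm\rfloor$ differs from $\beta^\pm-\alpha^\pm$ by less than $1$. This gives (1).

Away from thin collars of the lifts of $B$, some lift of $m$ agrees with the identity on $P^-$ and with $\gamma^k$ on $P^+$, provided that $\gamma$ is chosen in the direction of the twist. At infinity this lift fixes every $\xi^-+j$ and sends $\xi^++j$ to $\xi^++j+k$. This gives (2).

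In (3) we may assume $c\neq a$. Let $\tilde v$ cross $\tilde a$, and let $\ell^-,\ell^+$ be the lifts of $c$ which $\tilde v$ meets just before and just after $\tilde a$. They are consecutive edges in the dual tree of $c$, so by hypothesis some lift $\tilde y$ crosses both. Then $\tilde y$ crosses $\tilde a$, which separates $\ell^-$ from $\ell^+$. The heights of the strands of $\tilde v$ and $\tilde y$ at $\tilde a$ both equal the difference of the indices of $\ell^+$ and $\ell^-$.
\end{proof}

For $m$ and $k$ as in the lemma, (1) and (2) yield
\begin{equation}\label{twist}
n(\alpha,m\beta)\geq |k|-2-n(\alpha,\beta),
\end{equation}
as well as the following bound (compare \cite{Ru}, Lemma 3.1):
\begin{equation}\label{drift}
|n(\alpha,m\beta)-n(\alpha,\beta)|\leq 2\qquad\text{if }k=0 .
\end{equation}

\subsection{Sequences of curves with large twisting}

Here is our form of Behrstock's inequality.

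\begin{lem}\label{behr}
\begin{enumerate}
\item If $\dmax_a(u,v)\geq2$, then $u$ crosses $v$, and each strand in $\pi_u(a)$ is compatible with some strand in $\pi_u(v)$.
\item If $\dmax_a(u,v)\geq3$, then $\pi_u(a)\subset\pi_u(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $d=\dmax_a(u,v)$. By Lemma \ref{basic}(2) there are lifts $\tilde u,\tilde v$ crossing $\tilde a$ such that $\tilde v$ crosses $\tilde u,\gamma\tilde u,\dots,\gamma^{d-1}\tilde u$, and $\tilde a$ is the only lift of $a$ crossing both $\tilde u$ and $\tilde v$. In the dual tree of $u$, the lines of $\tilde a$ and $\tilde v$ then share the segment from the edge $\tilde u$ to the edge $\gamma^{d-1}\tilde u$. At each interior edge of this segment they define the same $u$-strand. If $d\geq3$, the interior edges cover a full period of the line of $\tilde a$, which proves (2).

If $d=2$, the only strand of $\pi_u(a)$ left to consider is that of $\tilde a$ at $\tilde u$. Suppose that it is not compatible with the strand of $\tilde v$ at $\tilde u$. By Lemma \ref{basic}(2), some lift $\tilde a'$ of $a$ crosses $\tilde v$, and $\tilde u$ is the unique lift of $u$ crossing both. Since $\gamma\tilde u$ crosses $\tilde a$ and $\tilde v$, we have $\tilde a'\neq\tilde a$. So $\tilde a'$ is a second lift of $a$ crossing $\tilde u$ and $\tilde v$, a contradiction.
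\end{proof}

A sequence of curves $c_0,\dots,c_{r+1}$, with $r\geq1$, is \emph{straight} if $\dmax_{c_j}(c_{j-1},c_{j+1})\geq3$ for $1\leq j\leq r$.

\begin{lem}\label{straight}
Any two terms of a straight sequence cross, and for $l<j<k$ we have
\[
\pi_{c_j}(c_{j-1})\subset\pi_{c_j}(c_l),\qquad \pi_{c_j}(c_{j+1})\subset\pi_{c_j}(c_k),\qquad \dmax_{c_j}(c_l,c_k)\geq3 .
\]
\end{lem}

\begin{proof}
We use induction on $k-l$. The first inclusion is trivial if $l=j-1$. Otherwise $\dmax_{c_{j-1}}(c_l,c_j)\geq3$ by induction, and Lemma \ref{behr}(2) applies. The second inclusion is symmetric. Together they give the inequality, and then $c_l$ crosses $c_k$ by Lemma \ref{behr}.
\end{proof}

The next two lemmas are quantitative versions of the usual ordering of large projections (see \cite{MM,BBF}). Suppose that $\dmax_b(x,y)\geq 8$. A curve $c$ crossing $b$ is \emph{early} if every strand in $\pi_b(c)$ is compatible with a strand in $\pi_b(x)$. It is \emph{late} if the same holds with $y$ in place of $x$. Thus $x$ is early and $y$ is late.

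\begin{lem}\label{early}
Suppose that $\dmax_b(x,y)\geq8$.
\begin{enumerate}
\item If $u$ is early and $v$ is late, then $\dmin_b(u,v)\geq4$. In particular no curve is both.
\item If $c$ crosses $b$ and $\dmax_c(x,y)\geq3$, then $c$ is early or late.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{basic} gives $\dmin_b(u,v)\geq\dmin_b(x,y)-2\geq4$, which is (1). For (2), Lemma \ref{basic}(1) shows that one of $\dmax_b(x,c)$ and $\dmax_b(c,y)$ is at least $3$. If it is the first, then $\pi_c(b)\subset\pi_c(x)$ by Lemma \ref{behr}(2). Hence $\dmax_c(b,y)\geq\dmax_c(x,y)-1\geq2$, and $c$ is late by Lemma \ref{behr}(1). If it is the second, then $c$ is early by symmetry.
\end{proof}

\begin{defn}
A sequence $x=c_0,c_1,\dots,c_r,c_{r+1}=y$, with $r\geq1$, is \emph{aligned} if for $1\leq j\leq r$
\[
\dmax_{c_j}(x,y)\geq4,\qquad \pi_{c_j}(c_{j-1})\subset\pi_{c_j}(x),\qquad \pi_{c_j}(c_{j+1})\subset\pi_{c_j}(y).
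\]
\end{defn}

\begin{lem}\label{aligned}
An aligned sequence remains aligned after either of the following operations.
\begin{enumerate}
\item Insert a curve $e$ between $c_j$ and $c_{j+1}$, where $0\leq j\leq r$ and $\dmax_e(c_j,c_{j+1})\geq4$.
\item Replace $c_j$ by a curve $e$, where $1\leq j\leq r$ and the following holds. There are a multicurve $B$ containing $c_j$ and $e$, a height function $h$ for $(B,e)$, and strands $\alpha\in\pi_e(c_{j-1})$, $\beta\in\pi_e(c_{j+1})$ with $|h(\beta)-h(\alpha)|\geq5$.
\end{enumerate}
\end{lem}

\begin{proof}
Observe first that
\begin{equation}\label{transfer}
\dmax_c(x,y)\geq4\ \text{ and }\ \pi_c(e)\subset\pi_c(y)\quad\Longrightarrow\quad\pi_e(c)\subset\pi_e(x).
\end{equation}
Indeed the hypotheses give $\dmax_c(e,x)\geq3$, and Lemma \ref{behr}(2) applies.

(1) If $j\geq1$, then $\pi_{c_j}(e)\subset\pi_{c_j}(c_{j+1})\subset\pi_{c_j}(y)$ by Lemma \ref{behr}(2). By \eqref{transfer} we get $\pi_e(c_j)\subset\pi_e(x)$, and this is trivial for $j=0$. The inclusions on the other side of $e$ are symmetric. It follows that $\dmax_e(x,y)\geq\dmax_e(c_j,c_{j+1})\geq4$.

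(2) By Lemma \ref{height}(3) with $c=c_j$, the value $h(\alpha)$ is attained on $\pi_e(x)$ and the value $h(\beta)$ on $\pi_e(y)$. So $\dmax_e(x,y)$, $\dmax_e(c_{j-1},y)$ and $\dmax_e(x,c_{j+1})$ are all at least $4$. Lemma \ref{behr}(2) gives $\pi_{c_{j-1}}(e)\subset\pi_{c_{j-1}}(y)$. Then $\pi_e(c_{j-1})\subset\pi_e(x)$, by \eqref{transfer} if $j>1$ and trivially if $j=1$. The other side is again symmetric.
\end{proof}

\section{Presentations of the groups generated by powers}

\subsection{Reducing words}

Let $(C,D)$ be saturated, with $D(a)\geq12$ for all $a$. The group $\G=\G(C,D)$ acts on curves through the natural map, and its relations imply $fZ_bf^{-1}=Z_{fb}$ for all $f\in\G$ and $b\in C$. A \emph{letter} with curve $a\in C$ is a power $Z_a^k$ with $k\neq0$. It acts as a power of $T_a$ whose exponent is at least $D(a)$ in absolute value. Conjugates of letters are letters. We use the same symbol for a word in letters and for its product.

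Fix a curve $x$ on $S$, and let $\G_x$ be the subgroup generated by the $Z_a$ with $a$ disjoint from $x$. It fixes $x$. For $f\in\G$, let $|f|$ be the least $l$ such that $f\in t_1\cdots t_l\,\G_x$ for some letters $t_1,\dots,t_l$. Multiplying $f$ on the left by a letter changes $|f|$ by at most $1$.

\begin{defn}
A word $w$ of $l$ letters \emph{reduces} $f$ if $|wf|=|f|-l$. A curve \emph{reduces} $f$ if it is the curve of a letter which does.
\end{defn}

Some curve reduces $f$ whenever $|f|\geq1$.

\begin{lem}\label{words}
\begin{enumerate}
\item If $w$ reduces $f$, then so does any word obtained from $w$ by deleting letters. The curves of the letters of $w$ are distinct.
\item If $w=w'w''$ reduces $f$ and the curve $b$ reduces $wf$, then $w'tw''$ reduces $f$ for some letter $t$ with curve $(w')^{-1}b$.
\item A curve which reduces $f$ crosses both $x$ and $fx$.
\end{enumerate}
\end{lem}

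\begin{proof}
The identity $w'tw''=(w't(w')^{-1})\,w'w''$ shows that inserting or deleting a letter amounts to multiplying on the left by a letter. This gives (2) and the first part of (1). Two letters with the same curve have a product which is trivial or a letter, so they cannot form a reducing word. This gives the rest of (1).

Let $t$ be a letter with curve $a$. If $a$ is disjoint from $fx$, then $tf=f(f^{-1}tf)\in f\G_x$. If $a$ is disjoint from $x$, then $t^{\pm1}t_1\cdots t_l\,\G_x=t_1'\cdots t_l'\,\G_x$, where $t_j'=t^{\pm1}t_jt^{\mp1}$. In both cases $|tf|=|f|$, which proves (3).
\end{proof}

\subsection{A Greendlinger lemma}

\begin{prop}\label{green}
If $|f|\geq1$, then some curve $b$ reducing $f$ satisfies
\[
\dmax_b(x,fx)\geq D(b)-4 .
\]
\end{prop}

The idea is the following. If all reducing curves have smaller twisting, then applying the letters of an aligned sequence of them produces a straight sequence. By induction the shorter element so obtained has a reducing curve with large twisting, and we use it to enlarge the original configuration. The difficulty is that the errors in \eqref{drift} can add up when one twists along curves which are disjoint from a given curve but cross each other. We rule this out by starting from a sequence of maximal length.

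\begin{proof}
Let $f$ be a counterexample with $|f|$ minimal, and put $y=fx$. Then:
\begin{enumerate}
\item[(a)] every curve $c$ reducing $f$ satisfies $\dmax_c(x,y)\leq D(c)-5$;
\item[(b)] if a nonempty word $w$ reduces $f$ and $wy\neq x$, then some curve $b$ reducing $wf$ satisfies $\dmax_b(x,wy)\geq8$.
\end{enumerate}
Here (b) follows from minimality, because $wy\neq x$ forces $|wf|\geq1$.

\medskip\noindent
\emph{Step 1. Some curve $c$ reducing $f$ has $\dmax_c(x,y)\geq4$.}

Let $t$ be a letter reducing $f$ whose curve $c$ has $i(x,c)$ as small as possible. We may assume $\dmax_c(x,y)\leq3$. Then $\dmin_c(x,ty)\geq7$ by \eqref{twist}, so $ty\neq x$. Let $b$ be given by (b) for $w=t$. By Lemma \ref{words}, $b\neq c$, and both $b$ and $b'=t^{-1}b$ reduce $f$.

If $b$ is disjoint from $c$, then $\dmax_b(x,y)\geq6$ by \eqref{drift}, and we are done. If $b$ crosses $c$, then so does $b'$. The choice of $c$ and Lemma \ref{basic}(4) give $\dmax_b(x,c)\leq1$ and $\dmax_{b'}(x,c)\leq1$. Two applications of Lemma \ref{basic}(1) now give
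\[
\dmax_{b'}(x,y)\geq\dmax_{b'}(c,y)-2=\dmax_b(c,ty)-2\geq\dmax_b(x,ty)-4\geq4 .
\]

\medskip\noindent
\emph{Step 2. Two maximal choices.}

Call an aligned sequence $x=c_0,c_1,\dots,c_r,c_{r+1}=y$ \emph{good} if $c_1,\dots,c_r$ are, from left to right, the curves of a word reducing $f$. Good sequences exist by Step 1, and they have $r\leq|f|$. Fix one with $r$ maximal.

Consider the words reducing $f$ which have the form
\[
w=m_1v_1m_2v_2\cdots v_{r-1}m_r,
\]
with subwords subject to two conditions:
\begin{itemize}
\item the curves of $m_j$ form a multicurve $B_j$ containing $c_j$, and for each $a\in B_j$ our sequence remains aligned when the single term $c_j$ is replaced by $a$;
\item the curves of $v_j$, which may be empty, are disjoint from $c_j$ and $c_{j+1}$.
\end{itemize}
Such words exist because the sequence is good, and they have at most $|f|$ letters. Fix one with the largest number of letters.

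\medskip\noindent
\emph{Step 3. A straight sequence from $x$ to $wy$.}

Put $p_0=p_1=1$, $p_j=m_1v_1\cdots m_{j-1}v_{j-1}$ for $2\leq j\leq r$, and $p_{r+1}=w$. Let $c_j'=p_jc_j$, so that $c_0'=x$ and $c'_{r+1}=wy$. Since $m_j$ fixes $c_j$, and $v_j$ fixes $c_j$ and $c_{j+1}$, we have
\begin{align}
(c_j',c_{j+1}')&=p_{j+1}(c_j,c_{j+1}) &&(0\leq j\leq r),\label{pair}\\
(c_{j-1}',c_j',c_{j+1}')&=p_j(c_{j-1},c_j,m_jc_{j+1}) &&(1\leq j\leq r).\label{triple}
\end{align}

Let $a\in B_j$ and let $h$ be a height function for $(B_j,a)$. The curve $a$ reduces $f$, so alignment and (a) give
\[
\dmax_a(c_{j-1},c_{j+1})\leq\dmax_a(x,y)\leq D(a)-5 .
\]
Hence the values of $h$ on $\pi_a(c_{j-1})$ and on $\pi_a(c_{j+1})$ differ by at most $D(a)-4$. By Lemma \ref{height}(2),
\begin{equation}\label{four}
|h(\beta)-h(\alpha)|\geq4\qquad\text{for all }\alpha\in\pi_a(c_{j-1}),\ \beta\in\pi_a(m_jc_{j+1}).
\end{equation}
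Taking $a=c_j$ and using \eqref{triple}, we see that $c_0',\dots,c_{r+1}'$ is straight. Lemma \ref{straight} shows that $wy\neq x$. It also shows that, with $x_j=p_j^{-1}x$ and $y_j=p_j^{-1}wy$,
\begin{equation}\label{incl}
\pi_{c_j}(c_{j-1})\subset\pi_{c_j}(x_j),\qquad\pi_{c_j}(m_jc_{j+1})\subset\pi_{c_j}(y_j).
\end{equation}
By \eqref{four}, \eqref{incl} and Lemma \ref{height} we have $\dmax_a(x_j,y_j)\geq3$, that is,
\begin{equation}\label{three}
\dmax_{p_ja}(x,wy)\geq3\qquad\text{for all }a\in B_j .
\end{equation}

\medskip\noindent
\emph{Step 4. The contradiction.}

Let $b$ be given by (b) for the word $w$. The terms early and late will refer to $b$ and the pair $(x,wy)$. By \eqref{three} and Lemma \ref{early}, each $c_j'$ which crosses $b$ is early or late. Let $k$ be the least index with $c_k'$ late, so $1\leq k\leq r+1$. Let $l<k$ be the largest index with $c_l'$ crossing $b$. Then $c_l'$ is early, and $b$ is disjoint from $c_j'$ for $l<j<k$. There are three cases.

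\smallskip
\emph{Case $k=l+1$.} Put $e=p_{l+1}^{-1}b$. By Lemma \ref{early}(1) and \eqref{pair}, $\dmin_e(c_l,c_{l+1})\geq4$. So inserting $e$ between $c_l$ and $c_{l+1}$ gives an aligned sequence. By Lemma \ref{words}(2) we can insert a letter with curve $e$ into $w$ after the prefix $p_{l+1}$ and still have a word reducing $f$. Deleting the superfluous letters shows that the longer sequence is good. This contradicts the choice of $r$.

\smallskip
\emph{Case $k\geq l+3$.} Put $j=l+1$ and $e=p_{j+1}^{-1}b$. Then $1\leq j\leq r-1$, and $e$ is disjoint from $c_j$ and $c_{j+1}$ by \eqref{pair}. By Lemma \ref{words}(2) we can append a letter with curve $e$ to $v_j$. This contradicts the choice of $w$.

\smallskip
\emph{Case $k=l+2$.} Put $j=l+1$ and $e=p_j^{-1}b$. By \eqref{triple}, $e$ crosses $c_{j-1}$ and $m_jc_{j+1}$. By Lemma \ref{words}(2) we obtain a word reducing $f$ by inserting a letter with curve $e$ just before $m_j$. We obtain another by inserting instead a letter with curve $e'=m_j^{-1}e$ just after $m_j$. In particular $e\notin B_j$.

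Suppose that $e$ crosses some $a\in B_j$. By \eqref{three}, the curve $p_ja$ is early or late. If it is late, then $\dmin_e(c_{j-1},a)\geq4$. If it is early, then
\[
\dmin_{e'}(a,c_{j+1})=\dmin_e(a,m_jc_{j+1})\geq4 .
\]
By the first condition on $w$ and Lemma \ref{aligned}(1), one of the sequences
\[
\dots,c_{j-1},e,a,c_{j+1},\dots\qquad\text{and}\qquad\dots,c_{j-1},a,e',c_{j+1},\dots
\]
is aligned. It is good, as one sees by deleting letters from the corresponding word above. This contradicts the choice of $r$.

So $B_j\cup\{e\}$ is a multicurve. Let $h$ be a height function for $(B_j\cup\{e\},e)$. Since $\dmin_e(x_j,y_j)=\dmin_b(x,wy)\geq6$, each value of $h$ on $\pi_e(x_j)$ differs by at least $5$ from each value on $\pi_e(y_j)$. By \eqref{incl} and Lemma \ref{height}(3), the same holds for $\pi_e(c_{j-1})$ and $\pi_e(m_jc_{j+1})$. As $m_j$ fixes $e$ and preserves $h$, it also holds for $\pi_e(c_{j-1})$ and $\pi_e(c_{j+1})$. By Lemma \ref{aligned}(2), the sequence remains aligned when $c_j$ is replaced by $e$. The letter with curve $e$ can therefore be added to $m_j$, which contradicts the choice of $w$.
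\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $f\in\G$ fixes $x$, then $\dmax_b(x,fx)=0$ for every $b$ crossing $x$. Proposition \ref{green} forces $|f|=0$. So the stabilizer of $x$ in $\G$ is $\G_x$, which implies (2).

For (1), choose curves $x_1,\dots,x_s$ such that every curve on $S$ crosses one of them. Let $C_j$ be the set of curves of $C$ disjoint from $x_1,\dots,x_j$, so that $C_0=C$ and $C_s=\emptyset$. Each pair $(C_j,D)$ is saturated. Let $K_j$ be the kernel of $\G(C_j,D)\to M(S)$.

An element of $K_j$ fixes $x_{j+1}$. By the first paragraph, applied to $(C_j,D)$, it is the image of an element of $\G(C_{j+1},D)$, and that element necessarily lies in $K_{j+1}$. So $K_{j+1}$ surjects onto $K_j$. Since $K_s$ is trivial, so is $K_0$. \qed

\subsection{Proof of Corollary \ref{homology}}

By Theorem \ref{main}, Conjecture \ref{conj} holds. Abelianizing the presentation gives the free abelian group on the set of orbits of curves. It remains to see that there are infinitely many orbits.

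Let $Y$ be a one-holed torus in the surface, with boundary $d$. Suppose that $x$ and $fx$ are non-separating curves in $Y$, where $f\in\G$. If $|f|\geq1$, take $b$ as in Proposition \ref{green}. If $b$ crossed $d$, Lemma \ref{basic} would give $\dmax_b(x,fx)\leq1$. So $b$ is disjoint from $d$. As it crosses $x$, it is a non-separating curve in $Y$. By induction on $|f|$, the curves $x$ and $fx$ differ by a product of $D$-th powers of twists along non-separating curves in $Y$ and their inverses.

The non-separating curves in $Y$ correspond to the cosets of $\langle T\rangle$ in $PSL(2,\Z)$, where $T$ is the image of a Dehn twist. Their orbits under the normal closure of $T^D$ correspond to the cosets of a finite cyclic subgroup in the $(2,3,D)$ triangle group. That group is infinite for $D\geq6$. \qed

\subsection{Proof of Theorem \ref{raag}}

We use one standard estimate. For a multitwist $m=\prod_eT_e^{l_e}$ and any curves $u,v$,
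\begin{equation}\label{ivanov}
i(u,mv)+i(u,v)\geq\sum_e(|l_e|-2)\,i(u,e)\,i(e,v)
\end{equation}
(\cite{I1}, Lemma 4.2). If there is only one factor, then $|l_e|-2$ may be replaced by $|l_e|$ (\cite{FM}, Proposition 3.4).

Under either hypothesis of the theorem, $D\geq5$ and $2D-9>N$. So Lemma \ref{basic}(4) gives, for any curves $a,u,v$,
\begin{equation}\label{big}
\dmax_a(u,v)\geq D-4\ \text{ and }\ i(a,v)\geq2\quad\Longrightarrow\quad i(u,v)>N .
\end{equation}

Let $w\in H(A)$ be nontrivial. We put it in the normal form of Cartier and Foata \cite{CF}; a similar form is used in \cite{Ko,Seo,Ru}. Write $w$ as a product of as few powers of generators as possible. The \emph{level} of a factor is the largest length of a subsequence of factors which ends with it and in which consecutive curves cross. Sorting the factors by level uses only commutation relations. This gives $w=m_1\cdots m_r$, where $m_j$ collects the factors of level $j$. The curves of $m_j$ are pairwise disjoint, and they are distinct by minimality. Each curve of $m_{j+1}$ crosses a curve of $m_j$.

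We keep the same symbols for the images in $M(S)$. Each $m_j$ is then a multitwist whose exponents are at least $D$ in absolute value. If $r=1$, the image of $w$ is nontrivial, so assume $r\geq2$. Working down from $j=r$, choose a curve $a_j$ of $m_j$ so that consecutive ones cross. Put $a_0=a_2$ and $a_{r+1}=a_{r-1}$, and set
\[
c_0=a_0,\qquad c_j=m_1\cdots m_{j-1}a_j\quad(1\leq j\leq r+1).
\]
The triple $(c_{j-1},c_j,c_{j+1})$ is the image of $(a_{j-1},a_j,m_ja_{j+1})$ under $m_1\cdots m_{j-1}$. By \eqref{twist},
\begin{equation}\label{angle}
\dmin_{c_j}(c_{j-1},c_{j+1})\geq D-2-\dmax_{a_j}(a_{j-1},a_{j+1}).
\end{equation}
For $j=1$ and $j=r$ the right hand side is $D-2$.

Call $j$ \emph{bad} if $\dmax_{a_j}(a_{j-1},a_{j+1})\geq D-4$. If $j$ is not bad, the right hand side of \eqref{angle} is at least $3$. If $D\geq N+5$, no index is bad, by Lemma \ref{basic}(4). So let $j$ be bad, in which case $D\geq\max(N+1,11)$ and $1<j<r$. We claim:
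\begin{enumerate}
\item[(i)] $i(c_{j-1},c_j)=i(c_j,c_{j+1})=1$;
\item[(ii)] the right hand side of \eqref{angle} is at least $D-4$ at the indices $j\pm1$, so that these are not bad;
\item[(iii)] $c_{j-1}$ crosses $c_{j+1}$.
\end{enumerate}

Claim (i) follows from \eqref{big}, because $i(c_j,c_{j\pm1})=i(a_j,a_{j\pm1})$ and $i(a_{j-1},a_{j+1})\leq N$.

For (ii), suppose that $\dmax_{a_{j+1}}(a_j,a_{j+2})\geq3$. Then $\pi_{a_j}(a_{j+1})\subset\pi_{a_j}(a_{j+2})$ by Lemma \ref{behr}, so $\dmax_{a_j}(a_{j-1},a_{j+2})\geq D-4$. Also $i(a_j,a_{j+2})\geq2$ by Lemma \ref{basic}(4). Now \eqref{big} gives $i(a_{j-1},a_{j+2})>N$, which is false. The index $j-1$ is symmetric.

For (iii), note that $i(c_{j-1},c_{j+1})=i(a_{j-1},m_ja_{j+1})$. This number does not change if we drop from $m_j$ the factors whose curve is disjoint from $a_{j-1}$ or from $a_{j+1}$. The factor along $a_j$ remains. By \eqref{ivanov} and its one-factor version, $i(c_{j-1},c_{j+1})+N$ is at least $D$ if one factor remains, and at least $2(D-2)\geq D$ otherwise. Since $D>N$, the claim follows.

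Now delete all $c_j$ with $j$ bad. By (ii), no two of them are adjacent, and by (iii) consecutive remaining curves cross. For bad $j$, claim (i) gives $\dmax_{c_{j+1}}(c_{j-1},c_j)\leq1$ and $\dmax_{c_{j-1}}(c_j,c_{j+1})\leq1$. By Lemma \ref{basic}(1), deleting $c_j$ thus lowers the bound \eqref{angle} at each of its neighbors by at most $2$. By (ii), a curve which loses one or both neighbors keeps a bound of at least $D-8\geq3$.

Under either hypothesis, then, the remaining sequence is straight. It contains $c_0,c_1,c_r,c_{r+1}$, and its bound at $c_1$ is at least $D-4$. Lemma \ref{straight} gives $\dmax_{c_1}(c_0,c_{r+1})\geq D-4$ and $\dmax_{c_r}(c_1,c_{r+1})\geq3$. The second inequality implies $i(c_1,c_{r+1})\geq2$. By \eqref{big},
\[
i(a_0,wa_{r+1})=i(c_0,c_{r+1})>N\geq i(a_0,a_{r+1}).
\]
Hence the image of $w$ in $M(S)$ is nontrivial. \qed

\end{document}
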